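\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\lie}{\mathfrak}
\newcommand{\Rb}{\mathfrak{R}}
\newcommand{\negl}{O(\lambda^{-\infty})}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Riesz transforms on connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E30, 42B20, 60B15}
\keywords{Riesz transform, sub-Laplacian, amenable group, exponential growth, heat semigroup, random walk}

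\begin{abstract}
Let $G$ be a connected Lie group with a right Haar measure, and let $\Delta$ be any left-invariant sub-Laplacian on $G$. We prove that the Riesz transforms $Y\Delta^{-1/2}$ and $Y\Delta^{-1}Z$, with $Y$ and $Z$ horizontal, are bounded on $L^p(G)$ for every $p\in(1,\infty)$. The new case is that of amenable groups of exponential growth, where the full range of $p$ was known only for distinguished operators on certain groups of rank one. The proof compares $\Delta$ with a sub-Laplacian on a group of polynomial growth by means of random walk estimates. On the solvable extension of a stratified group $N$ we also prove that the adjoint Riesz transforms in the directions of $N$ are of weak type $(1,1)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected Lie group with Lie algebra $\lie g$. The spaces $L^p(G)$ will always refer to a right Haar measure $\mu$. Take left-invariant vector fields $X_1,\dots,X_d$ that generate $\lie g$, and call their real linear combinations horizontal. The sub-Laplacian
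\[
\Delta=-\sum_{j=1}^d X_j^2
\]
is nonnegative and essentially self-adjoint on $L^2(G)$. Our main result says that its Riesz transforms are bounded, with no assumption on $G$ or $\Delta$.

\begin{thm}\label{thm:main}
Let $Y,Z$ be horizontal vector fields and let $p\in(1,\infty)$.
\begin{enumerate}[label=(\roman*)]
\item The Riesz transform $Y\Delta^{-1/2}$ is bounded on $L^p(G)$, and
\[
\sum_{j=1}^d\|X_jf\|_p\sim\|\Delta^{1/2}f\|_p\qquad\forall f\in C_c^\infty(G).
\]
\item The Riesz transform $Y\Delta^{-1}Z$ is bounded on $L^p(G)$.
\end{enumerate}
\end{thm}

These operators are defined in Section \ref{ss:def}.

Our starting point is the work of Martini and Vallarino \cite{MV}. They consider
\begin{equation}\label{eq:MV}
G=N\rtimes\RR,\qquad \Delta=-\sum_{j=0}^qX_j^2,\qquad X_0=\partial_u,\quad X_j=e^u\breve X_j\ \ (1\le j\le q),
\end{equation}
where $\RR$ acts by dilations on a stratified group $N$, and $\breve X_1,\dots,\breve X_q$ is a basis of the first layer. Using the Calder\'on--Zygmund theory of Hebisch and Steger \cite{HS}, they bound $Y\Delta^{-1/2}$ for $p\le2$ and $Y\Delta^{-1}Z$ for all $p\in(1,\infty)$, with weak type and Hardy space endpoints.

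The range $p>2$ for first-order transforms has since been reached in several cases. After a result of Gaudry and Sj\"ogren \cite{GS} on one transform on the $ax+b$ group, Martini \cite{Ma} settled \eqref{eq:MV} for abelian $N$, and Martini and Plewa \cite{MP} for all $N$. Liu and Martini \cite{LM} treated the distinguished Laplacian on Damek--Ricci spaces. These proofs rely on explicit formulas attached to one particular operator.

For $p\le2$ the structure of the group is now known to be irrelevant. The solution of the Coulhon--Duong conjecture by Chen, Jiang, Li and Li \cite[Section 5]{CJLL} covers local Dirichlet forms, so $Y\Delta^{-1/2}$ is always of weak type $(1,1)$. For $p>2$ there is no such universal result on manifolds; see \cite{CDLY} for references and for a sufficient condition. Finally, Theorem \ref{thm:main} is due to Alexopoulos \cite{Al} when $G$ has polynomial growth. When $G$ is not amenable it follows from the spectral gap, by an argument going back to Lohou\'e \cite{Lo}.

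Thus our contribution concerns amenable groups of exponential growth. To our knowledge, the result is new already for the group $\mathrm{Sol}$, for general Iwasawa $NA$ groups of higher rank, and for general sub-Laplacians on the groups in \eqref{eq:MV}.

The proof shows that in some directions the heat semigroup decays faster than the Riesz transform bounds require. A Lie algebra is of type R if every $\ad X$ has purely imaginary spectrum. For amenable $G$, the \emph{exponential radical} $\lie e$ is the smallest ideal such that $\lie g/\lie e$ is of type R. Set
\[
\gamma_p=1+\min\{1/p,1-1/p\}.
\]

\begin{thm}\label{thm:decay}
Let $G$ be amenable, $Z\in\lie e$, $p\in(1,\infty)$ and $\gamma<\gamma_p$. Then
\[
\|Ze^{-t\Delta}\|_{p\to p}\lesssim t^{-\gamma/2}\qquad\forall t\ge1.
\]
\end{thm}

In the setting \eqref{eq:MV}, $\lie e$ is the Lie algebra of $N$, and for $p\ge2$ the threshold $\gamma_p$ cannot be raised (Remark \ref{rem:sharp}).

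One cannot add to Theorem \ref{thm:main} the weak type $(1,1)$ of all the adjoints $\Delta^{-1/2}Y$: by a counterexample of Hormozi, reported in \cite[Section 1]{Li}, it fails for $\Delta^{-1/2}X_0$ on $ax+b$ groups. For $X_1,\dots,X_q$ in \eqref{eq:MV}, this endpoint is known when $N$ is abelian \cite{GS,Ma}, and the nonabelian case is raised as a problem in \cite{MP}. We settle it by a separate argument.

\begin{thm}\label{thm:weak}
In the setting \eqref{eq:MV}, with $N$ any stratified group, $\Delta^{-1/2}Y$ is of weak type $(1,1)$ for all $Y\in\Span\{X_1,\dots,X_q\}$.
\end{thm}

Let us describe the proof of Theorem \ref{thm:main}. By transference we may assume that $G=E\rtimes L$, where $E$ is nilpotent and exponentially distorted, and $L$ has polynomial growth. Let $\Delta_L$ be the projection of $\Delta$ to $L$. In view of Alexopoulos's theorem, the main task is to control $\Delta_L^{1/2}$ by $\Delta^{1/2}$ at low frequencies. For this we show that the operators
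\[
(1-e^{-\rho^2\Delta_L})\,e^{-\lambda^2\rho^2\Delta},\qquad\rho\ge1,
\]
satisfy a square function estimate with constant $O(\lambda^{-\gamma})$ for some $\gamma>1$. Modulo $E$ this is immediate, and a telescoping argument (Lemma \ref{lem:lift}) allows us to deal with $E$ one abelian layer at a time.

On a layer which $G$ dilates by a factor $e^{\alpha(g)}$, the only paths of the diffusion that matter are those along which $\alpha$ stays low. They have probability about $\lambda^{-1}$. The Wiener--Hopf factorisation \cite[Chapter XII]{Fe} and the maximal ergodic theorem turn this into a square function estimate on every $L^p$. On $L^2$ the bound improves to about $\lambda^{-3/2}$, by an abstract version of the $t^{-3/2}$ decay found in \cite[Proposition 3.7]{MV}. Interpolation then gives an exponent larger than $1$. The use of confined paths and of ladder epochs on solvable groups is classical; see \cite{El,Va}.

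\bigskip

Section \ref{s:prelim} collects the results that we quote and describes the geometry of amenable groups. Section \ref{s:heat} contains the semigroup estimates and the proof of Theorem \ref{thm:decay}. Theorems \ref{thm:main} and \ref{thm:weak} are proved in Section \ref{s:riesz}.

\bigskip

We write $c$ and $C$ for positive constants whose values may change. The notation $A\lesssim B$ stands for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may depend on the group, the vector fields and all exponents. A quantity is $\negl$ if it is $O(\lambda^{-k})$ for every $k$.

\section{Preliminaries}\label{s:prelim}

\subsection{Convolution operators and the heat semigroup}

We identify a finite real Borel measure $\sigma$ on $G$ with the operator
\[
\sigma f(x)=\int_Gf(xg)\di\sigma(g).
\]
Composition of operators is convolution of measures, and the adjoint $\sigma^*$ is the image of $\sigma$ under inversion. The total variation $\|\sigma\|$ dominates every norm $\|\sigma\|_{p\to p}$. We write $\delta_g$ for the Dirac mass at $g$, and $P_t=e^{-t\Delta}$.

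Let $|g|$ be the distance from $g$ to the identity for a fixed left-invariant Riemannian metric. The Carnot--Carath\'eodory distance $\varrho(g)$ satisfies $|g|\lesssim\varrho(g)\lesssim1+|g|$. Integration along horizontal curves gives
\begin{equation}\label{eq:curve}
\|(\delta_g-1)P_t\|_{2\to2}\le\varrho(g)\,\|\Delta^{1/2}P_t\|_{2\to2}\le\varrho(g)\,t^{-1/2}.
\end{equation}

We use the following known facts, in which $p\in(1,\infty)$.

\begin{enumerate}[label=(F\arabic*)]
\item\label{f:heat} The $P_t$, $t>0$, are symmetric probability measures of full support, and $\sup_{t\le1}\int e^{C|g|}\di P_t(g)<\infty$ for every $C$. For $X\in\lie g$, the operator $XP_1$ is a finite measure with finite moments of all orders \cite{ER,VSC}.
\item\label{f:local} If $\omega>0$ is large, then the $X_j(\omega+\Delta)^{-1/2}$ are bounded on $L^p(G)$ \cite{BER,BPTV}.
\item\label{f:poly} $G$ has polynomial growth if and only if $\lie g$ is of type R \cite{Gu1}. In that case $P_t\{|g|>u\sqrt t\}\lesssim e^{-cu^2}$ for all $t,u>0$, by the Gaussian bounds in \cite[Chapter VIII]{VSC}, and $\|X_jf\|_p\lesssim\|\Delta^{1/2}f\|_p$ \cite{Al}.
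\item\label{f:gap} If $G$ is not amenable, then $\|P_1\|_{2\to2}<1$ \cite{BC}.
\item\label{f:transf} If $G$ is amenable and $\pi$ is a strongly continuous isometric representation of $G$ on an $L^p$ space, then $\|\int\pi(g)\di\sigma(g)\|_{p\to p}\le\|\sigma\|_{p\to p}$ for every finite measure $\sigma$ \cite[Chapter 2]{CW}.
\end{enumerate}

The $X_j$ need not be linearly independent here, since $\Delta$ can be rewritten in terms of a basis of their span.

\subsection{Square function estimates}\label{ss:square}

For a set $\mathcal T$ of operators, let $\Rb_p(\mathcal T)$ be the least constant $C$ such that
\[
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_p\le C\,\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\]
for all finite sequences $T_k\in\mathcal T$ and $f_k\in L^p(G)$. The same inequality then holds with integrals in place of sums. We call $\mathcal T$ \emph{R-bounded} if $\Rb_p(\mathcal T)<\infty$ for all $p\in(1,\infty)$.

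The quantity $\Rb_p$ is subadditive and submultiplicative. It does not increase under averaging, or when positive operators are replaced by operators that they dominate pointwise. Moreover $\Rb_2(\mathcal T)=\sup_{T\in\mathcal T}\|T\|_{2\to2}$, and $\log\Rb_p(\mathcal T)$ is convex in $1/p$ by the Riesz--Thorin theorem.

Let $e^{-t\mathcal L}$ be a symmetric Markov semigroup on $L^2(G)$ and let $p\in(1,\infty)$. By \cite{Co}, $\mathcal L$ has a bounded $H^\infty$ calculus on $L^p(G)$ in a sector of half-angle less than $\pi/2$. We need two standard consequences \cite[Chapter 10]{HNVW}. First, the sets $\{e^{-t\mathcal L}\}_{t>0}$ and $\{t\mathcal Le^{-t\mathcal L}\}_{t>0}$ are R-bounded. Second, if $\psi(x)$ is $x^{1/2}e^{-x}$ or $x^{-1/2}(1-e^{-x})$, then
\begin{equation}\label{eq:LP}
\Big\|\Big(\int_0^\infty|\psi(\rho^2\mathcal L)f|^2\frac{\di\rho}{\rho}\Big)^{1/2}\Big\|_p\sim\|f\|_p
\end{equation}
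for all $f$ in the $L^p$-closure of the range of $\mathcal L$.

\begin{lem}\label{lem:ergodic}
For any probability measure $\nu$ on $G$, the averages $\nu_{(J)}=J^{-1}\sum_{0\le j<J}\nu^j$, $J\ge1$, form an R-bounded set.
\end{lem}
\begin{proof}
For $w\ge0$, Jensen's inequality gives
\[
\int\sum_k|\nu_{(J_k)}f_k|^2\,w\di\mu\le\int\sum_k|f_k|^2\,\sup_J\nu_{(J)}^*w\di\mu.
\]
If $p>2$, apply the Hopf--Dunford--Schwartz maximal ergodic theorem to $\nu^*$ on the dual of $L^{p/2}(G)$. The case $p<2$ follows by duality.
\end{proof}

\subsection{Amenable groups}

We call a semidirect product $E\rtimes L$ a \emph{model group} if it has the following properties.

\begin{enumerate}[label=(M\arabic*)]
\item\label{m:1} $E$ is a simply connected nilpotent Lie group, and $L$ is a connected Lie group of polynomial growth.
\item\label{m:2} For some $D\in\lie l$, the algebra $\lie e$ is generated by two $\ad D$-invariant subspaces $\lie e_+$ and $\lie e_-$, on which the eigenvalues of $\ad D$ have positive and negative real parts respectively.
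\item\label{m:3} There are closed connected normal subgroups $\{e\}=H_0\subset\dots\subset H_M=E$ of $E\rtimes L$ such that each $H_i/H_{i-1}$ is a Euclidean vector group. On it, conjugation by $g$ is $e^{\alpha_i(g)}$ times an orthogonal map, where $\alpha_i:E\rtimes L\to\RR$ is a continuous homomorphism.
\end{enumerate}

Model groups are amenable. The next two lemmas are variants of known facts on the exponential radical \cite{Gu2,Os}.

\begin{lem}\label{lem:model}
Every amenable connected Lie group $G$ is the image of a model group $E\rtimes L$ under a homomorphism that maps the Lie algebra of $E$ onto the exponential radical of $\lie g$.
\end{lem}
\begin{proof}
By amenability, $\lie g=\lie r+\lie k$, with $\lie r$ the radical and $\lie k$ compact semisimple. The ideal $[\lie g,\lie r]$ is nilpotent and annihilates every finite-dimensional irreducible real $\lie g$-module $V$. So $\lie r$ acts on $V$ by operators commuting with $\lie g$. By Schur's lemma they are scalars for a real or complex structure on $V$ preserved by $\lie g$. Choose a $\lie k$-invariant inner product on $V$, Hermitian in the complex case. Then every $X\in\lie g$ acts as a real scalar $\alpha_V(X)$ plus a skew-symmetric map, and $\alpha_V$ vanishes on $\lie k$.

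Choose $D\in\lie r$ with $\alpha_V(D)\ne0$ for each composition factor $V$ of the adjoint module such that $\alpha_V\neq0$. Decompose $\lie g=\bigoplus_{s\in\RR}\lie g_s$ according to the real parts of the eigenvalues of $\ad D$, so that $[\lie g_s,\lie g_{s'}]\subseteq\lie g_{s+s'}$. Set $\lie l=\lie g_0$ and $\lie e_\pm=\bigoplus_{\pm s>0}\lie g_s$, and let $\lie e$ be the subalgebra generated by $\lie e_+$ and $\lie e_-$. Then $\lie l$ normalises $\lie e$ and $\lie g=\lie e+\lie l$, so $\lie e$ is an ideal. Also $\lie e\subseteq[\lie g,\lie r]$, because $\ad D$ is invertible on $\lie e_\pm$.

Intersect a composition series of $\lie g$ with $\lie l$. Each nonzero quotient embeds as an $\lie l$-module in a composition factor $V$. Necessarily $\alpha_V(D)=0$, hence $\alpha_V=0$. So $\lie l$ and $\lie g/\lie e$ are of type R. Any ideal with a quotient of type R contains $\lie e_\pm$, and therefore $\lie e$ is the exponential radical.

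Let $E\rtimes L$ be the simply connected group with Lie algebra $\lie e\rtimes\lie l$. The homomorphism $(Z,Y)\mapsto Z+Y$ integrates to a surjection onto $G$. Properties \ref{m:1} and \ref{m:2} are clear. A composition series of the $\lie g$-module $\lie e$ gives \ref{m:3}; its factors are abelian because $\lie e$ acts trivially on them.
\end{proof}

Given $X_1,\dots,X_d$ on $G$, choose preimages on the model group and append a basis of the Lie algebra of the kernel. These fields generate the Lie algebra of the model group. If $\tilde P_t$ is their heat semigroup and $\tilde X$ is a preimage of $X\in\lie g$, then the measure $\tilde X\tilde P_t$ is mapped to $XP_t$. By \ref{f:transf}, applied to right translations on $L^p(G)$, the norm $\|\cdot\|_{p\to p}$ of a measure does not increase under this map. We refer to this as \emph{transference}.

\subsection{Metric estimates on model groups}\label{ss:metric}

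Let $G=E\rtimes L$ be a model group with a sub-Laplacian $\Delta$. Let $Y_j$ be the component of $X_j$ in $\lie l$. Then $\Delta_L=-\sum_jY_j^2$ is a sub-Laplacian on $L$. We regard the $P_t^L=e^{-t\Delta_L}$ as measures on $G$ carried by $L$. Note that $P_t$ and $P_t^L$ have the same image in $G/E$.

Fix an inner product on $\lie e$ that induces the Euclidean structures in \ref{m:3}. On each $H_i$ it defines a left-invariant Riemannian length $|\cdot|_{H_i}$ and a Laplacian $\Delta_{H_i}$. Set
\[
A_i(r)=\exp(-e^{2r}\Delta_{H_i}),\qquad A_0(r)=1.
\]
This is a symmetric probability measure carried by $H_i$. We now show that, in the metric of $G$, it is concentrated at distance $O(r)$ from the identity.

\begin{lem}\label{lem:distortion}
For $z\in H_i$ we have $1+|z|\sim\log(2+|z|_{H_i})$.
\end{lem}
\begin{proof}
On a simply connected nilpotent group $H$ one has $|z|_H\le\|\log z\|\le C(1+|z|_H)^C$ \cite{Gu1}. So we may assume that $H_i=E$.

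Let $g=x_1\cdots x_n$, where $x_k=z_kl_k$ with $z_k\in E$ and $l_k\in L$, and put $y_k=l_1\cdots l_k$. Then $g=zy_n$ with $z=\prod_ky_{k-1}z_ky_{k-1}^{-1}$, whence
\begin{equation}\label{eq:product}
|z|_E\le\sum_{k=1}^ne^{C|y_{k-1}|}\,|z_k|_E.
\end{equation}
Any $g=zl$ is a product of at most $1+|g|$ elements of the closed unit ball, so
\begin{equation}\label{eq:component}
\log(2+|z|_E)\lesssim1+|zl|\qquad\forall z\in E,\ l\in L.
\end{equation}

For the converse, let $W\in\lie e_\pm$ and $a=\exp(\pm D)$. From $\exp W=a^n\exp(\Ad(a^{-n})W)a^{-n}$ we get $|\exp W|\lesssim\log(2+\|W\|)$. The $k$th quotient of the lower central series of $\lie e$ has a basis of iterated brackets of elements $W_1,\dots,W_k\in\lie e_+\cup\lie e_-$. The multiple of such a bracket by $s\in\RR$ is represented by the iterated group commutator of $\exp(sW_1),\exp W_2,\dots,\exp W_k$. Treating $k=1,2,\dots$ in turn and using the Baker--Campbell--Hausdorff formula, we write any $z\in E$ as a product of boundedly many factors $\exp W$, with $W\in\lie e_+\cup\lie e_-$ and $\|W\|\le C(1+\|\log z\|)^C$. Hence $|z|\lesssim\log(2+\|\log z\|)$.
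\end{proof}

\begin{lem}\label{lem:tails}
Let $r,u\ge1$ and $0<t\le r^2$. Each of the measures $P_t$, $P_t^L$ and $A_i(r)$ gives mass $O(e^{-cu})$ to the set $\{|g|>ur\}$.
\end{lem}
\begin{proof}
For $P_t^L$ this follows from \ref{f:poly}. By \ref{f:poly} on $H_i$, the mean of $|z|_{H_i}$ under $A_i(r)$ is $O(e^r)$. So the claim for $A_i(r)$ follows from Lemma \ref{lem:distortion} and Markov's inequality.

For $P_t$, let $n=\lceil t\rceil$ and $g=x_1\cdots x_n$, with the $x_k$ independent of law $P_{t/n}$. By \eqref{eq:product} and Lemma \ref{lem:distortion},
\[
|g|\lesssim\max_{k\le n}|y_k|+\log\Big(2+\sum_{k\le n}|z_k|_E\Big).
\]
By \eqref{eq:component} and \ref{f:heat}, $\EE|z_k|_E\lesssim1$. So the logarithm exceeds $ur$ with probability $O(r^2e^{-ur})=O(e^{-u/2})$. Conditioning on the first $k$ with $|y_k|>2ur$ gives
\[
\PP\Big(\max_{k\le n}|y_k|>2ur\Big)\le\PP(|y_n|>ur)+\max_{k\le n}\PP(|y_k^{-1}y_n|>ur).
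\]
This is $O(e^{-cu})$, since $y_k^{-1}y_n$ has law $P^L_{(n-k)t/n}$.
\end{proof}

\section{Heat semigroup estimates on model groups}\label{s:heat}

We keep the notation of Section \ref{ss:metric} and fix $p\in(1,\infty)$.

\subsection{Estimates modulo a normal subgroup}

A \emph{family} is an operator or a measure depending on two parameters $\lambda\ge2$ and $\rho\ge1$, which we usually omit. All estimates are uniform in $\rho$. For a family $T$ we write $\Rb_p(T)$ for $\Rb_p(\{T:\rho\ge1\})$, which is a function of $\lambda$. We call $T$ \emph{negligible} if $\Rb_r(T)=\negl$ for all $r\in(1,\infty)$.

A family of measures $\sigma$ has \emph{range} $b\ge0$ if $\|\sigma\|=O(1)$, $\Rb_r(\sigma)=O(1)$ for all $r\in(1,\infty)$, and
\[
|\sigma|\{|g|>\lambda^{b'}\rho\}=\negl\qquad\forall b'>b.
\]
This property is preserved by sums, products and adjoints, and by increasing $b$. By Section \ref{ss:square} and Lemma \ref{lem:tails}, $A_i(\lambda^b\rho)$ has range $b$, and so do $P_t$ and $P_t^L$ when $t\lesssim\lambda^{2b}\rho^2$. For such families only large $\lambda$ needs attention in the estimates below.

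Averaging over $H_i$ beyond the range of $\sigma$ amounts to passing to $G/H_i$, in the following sense.

\begin{lem}\label{lem:quotient}
Let $\sigma$ have range $b$, let $\bar\sigma$ be its image in $G/H_i$, and let $A=A_i(\lambda^a\rho)$ with $a>b$. Then
\[
\|\sigma A\|_{2\to2}\le\|\bar\sigma\|+\negl.
\]
If $\|\bar\sigma\|=\negl$, then $\sigma A$ and $A\sigma$ are negligible.
\end{lem}
\begin{proof}
Fix $b'\in(b,a)$. In proving the inequality we may assume that $\sigma$ is carried by the compact ball $\Omega=\{|g|\le\lambda^{b'}\rho\}$. Let $s$ be a Borel section of the projection of $\Omega$ onto its image in $G/H_i$. Every $g\in\Omega$ equals $s(\bar g)z$ with $z\in H_i$ and $|z|\le2\lambda^{b'}\rho$. By Lemma \ref{lem:distortion} and the analogue of \eqref{eq:curve} for $\Delta_{H_i}$,
\[
\|(\delta_g-\delta_{s(\bar g)})A\|_{2\to2}=\|(\delta_z-1)A\|_{2\to2}\le\exp(C\lambda^{b'}\rho-\lambda^a\rho).
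\]
So, up to an error $\negl$, we may replace $\sigma$ by $\int\delta_{s(x)}\di\bar\sigma(x)$, whose total variation is at most $\|\bar\sigma\|$.

If $\|\bar\sigma\|=\negl$, then $\Rb_2(\sigma A)=\negl$, while $\Rb_r(\sigma A)=O(1)$ for all $r$. By interpolation $\sigma A$ is negligible. The same holds for $A\sigma=(\sigma^*A)^*$.
\end{proof}

Let $B$ be a family of range $0$ that does not depend on $\lambda$. We say that $B$ is \emph{good} if
\[
\Rb_p(BP_{\lambda^2\rho^2})\lesssim\lambda^{-\gamma}\qquad\forall\gamma<\gamma_p,
\]
and that $B$ is \emph{good modulo $H_i$} if
\[
\Rb_p\big(BP_{\lambda^2\rho^2}A_i(\lambda^a\rho)\big)\lesssim\lambda^{-\gamma}\qquad\forall\gamma<\gamma_p,\ a>1.
\]

\begin{lem}\label{lem:lift}
If $1-A_i(\rho)$ is good and $B$ is good modulo $H_i$, then $B$ is good.
\end{lem}
\begin{proof}
Fix $\gamma\in(0,\gamma_p)$ and an integer $n>4$. Write $t_j=\lambda^{2j}\rho^2$ and $A^{(k)}=A_i(\lambda^k\rho)$. For integers $j,k\ge0$ we have
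\begin{align}
\Rb_p(BP_{t_j}A^{(k)})&\lesssim\lambda^{-\gamma j}&&\text{if }k>j,\label{eq:h1}\\
\Rb_p((1-A^{(k)})P_s)&\lesssim\lambda^{-\gamma(n-k)}&&\text{if }s\ge t_n.\label{eq:h2}
\end{align}
Indeed, \eqref{eq:h1} is the hypothesis on $B$ with parameters $(\lambda^j,\rho)$, and \eqref{eq:h2} follows from the other hypothesis with parameters $(\lambda^{n-k},\lambda^k\rho)$. The cases $j=0$ and $k\ge n$ are trivial.

Set $U_j=BP_{t_j}A^{(j+2)}P_{2t_n-t_j}$ for $0\le j\le n$. By \eqref{eq:h2} and \eqref{eq:h1},
\[
\Rb_p(BP_{2t_n}-U_0)\lesssim\lambda^{-\gamma(n-2)},\qquad\Rb_p(U_n)\lesssim\lambda^{-\gamma n}.
\]
For $j<n$ and $s=t_{j+1}-t_j$ we have
\[
U_j-U_{j+1}=BP_{t_j}D_jP_{2t_n-t_{j+1}},\qquad D_j=A^{(j+2)}P_s-P_sA^{(j+3)}.
\]
The families $1-A^{(j+1)}$ and $(1-A^{(j+1)})P_s$ have range $j+1$, and $D_j$ has range $j+3$. All three have zero image in $G/H_i$. By Lemma \ref{lem:quotient}, $(1-A^{(j+1)})D_j$ and $D_jA^{(j+4)}$ are negligible. So $U_j-U_{j+1}$ differs by a negligible family from
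\[
\big[BP_{t_j}A^{(j+1)}\big]\,D_j\,\big[(1-A^{(j+4)})P_{2t_n-t_{j+1}}\big].
\]
By \eqref{eq:h1} and \eqref{eq:h2}, $\Rb_p(U_j-U_{j+1})\lesssim\lambda^{-\gamma j}\lambda^{-\gamma(n-j-4)}$. Summing over $j$ gives
\[
\Rb_p(BP_{2\lambda^{2n}\rho^2})\lesssim\lambda^{-\gamma(n-4)}.
\]
With $\sqrt2\lambda^n$ as the new parameter, this is the required bound with exponent $\gamma(1-4/n)$. Since $n$ and $\gamma$ are arbitrary, $B$ is good.
\end{proof}

\subsection{A decomposition of the heat semigroup}

We split $P_\tau$ into the contribution of paths that visit a point where a given homomorphism is large, and a small remainder.

\begin{lem}\label{lem:ladder}
Let $\alpha:G\to\RR$ be a nonzero continuous homomorphism, let $\epsilon\in(0,1)$, and put $\tau=\lambda^2\rho^2/2$. There are families of nonnegative measures $\kappa$ on $G$ and $\theta$ on $G\times[1,\infty)$ such that
\[
P_\tau=\kappa+\int\delta_gP_s\di\theta(g,s),\qquad\int e^{-\alpha(g)}\di\theta(g,s)\le e^{-c\lambda^\epsilon\rho},
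\]
and $\|\kappa\|+\Rb_r(\kappa)\lesssim\lambda^{2\epsilon-1}$ for all $r\in(1,\infty)$.
\end{lem}
\begin{proof}
Let $g_m=x_1\cdots x_m$, where the $x_k$ are independent of law $P_1$. Then $\alpha(g_m)$ is a centred Gaussian random walk. It is nondegenerate because the $X_j$ generate $\lie g$. Let $0=T_0<T_1<\cdots$ be its ladder epochs, that is, the times at which it exceeds all its earlier values. The pairs $(T_j-T_{j-1},g_{T_{j-1}}^{-1}g_{T_j})$ are independent and identically distributed. Hence $g_{T_j}$ has law $\nu^j$, where $\nu$ is the law of $g_{T_1}$, and $\EE e^{-\alpha(g_{T_j})}=e^{-cj}$ for some $c>0$. By Sparre Andersen's theorem \cite[Section XII.7]{Fe}, $\PP(T_1>n)=4^{-n}\binom{2n}{n}\ge1/(2\sqrt n)$. Therefore
\begin{equation}\label{eq:SA}
\PP(T_j\le n)\le\PP(T_1\le n)^j\le e^{-j/(2\sqrt n)}.
\end{equation}

Set
\[
n=\lfloor\tau/2\rfloor,\qquad J=\lceil\lambda^\epsilon\rho\rceil,\qquad J'=\lceil\lambda^{1+\epsilon}\rho\rceil.
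\]
Let $\kappa_m$ be the law of $g_m$ restricted to the event $\{T_J>m\}$, and put $\kappa=\kappa_nP_{\tau-n}$. Let $\theta$ be the law of $(g_{T_J},\tau-T_J)$ restricted to $\{T_J\le n\}$. The decomposition of $P_\tau$ is then the Markov property, and the bound for $\theta$ is clear.

To estimate $\kappa$, we first consider $K=n^{-1}\sum_{m=1}^n\kappa_m$. Fix $m\le n$. As $P_1$ is symmetric, the reversed walk $g_k'=g_m^{-1}g_{m-k}$, $0\le k\le m$, has the same law as the original one. Let $\eta_m$ be the law of $g_m$ restricted to the event that the reversed walk has at least $J'$ ladder epochs in $[1,m]$. Then $\eta_m\le P_m$, and $\|\eta_m\|\le e^{-\lambda^\epsilon}$ by \eqref{eq:SA}. By interpolation, $\eta=n^{-1}\sum_{m=1}^n\eta_m$ is negligible.

Let $v\in[0,m]$ be the almost surely unique time at which $\alpha(g_v)$ is largest. Then $v$ is a ladder epoch of the walk, $m-v$ is a ladder epoch of the reversed walk, and $g_m=g_v(g'_{m-v})^{-1}$. For fixed $v$, the first $v$ steps of the walk and the first $m-v$ steps of the reversed walk are independent. So, if $\nu_{j,v}$ is the law of $g_v$ restricted to $\{T_j=v\}$, then
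\[
\kappa_m\le\eta_m+\sum_{0\le j<J}\ \sum_{0\le k<J'}\ \sum_{v=0}^m\nu_{j,v}\,\nu_{k,m-v}^*.
\]
Since $\sum_v\nu_{j,v}=\nu^j$, summation over $m$ gives
\[
K\le\eta+\frac{JJ'}{n}\,\nu_{(J)}\,\nu_{(J')}^*.
\]
Now $JJ'/n\lesssim\lambda^{2\epsilon-1}$, and $\nu$ does not depend on $\lambda$ or $\rho$. By Lemma \ref{lem:ergodic}, $\|K\|+\Rb_r(K)\lesssim\lambda^{2\epsilon-1}$.

Finally, $\kappa\le\kappa_mP_{\tau-m}$ for every $m\le n$, because $\{T_J>n\}\subseteq\{T_J>m\}$. Hence $\|\kappa\|\le\|K\|$ and, for $f\ge0$,
\[
\kappa f\le K\Big(\max_{m\le n}P_{\tau-m}f\Big)\le K\Big(P_\tau f+\int_{1/2}^1|s\tau\Delta P_{s\tau}f|\frac{\di s}{s}\Big).
\]
Minkowski's inequality and the R-boundedness of $\{P_t\}$ and $\{t\Delta P_t\}$ give $\Rb_r(\kappa)\lesssim\Rb_r(K)$.
\end{proof}

\subsection{The main estimates}

\begin{prp}\label{prp:layer}
For $1\le i\le M$, the family $1-A_i(\rho)$ is good modulo $H_{i-1}$.
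\end{prp}
\begin{proof}
Fix $a>1$ and write
\[
B=1-A_i(\rho),\qquad t=\lambda^2\rho^2,\qquad A=A_{i-1}(\lambda^a\rho),\qquad\alpha=\alpha_i.
\]
We must estimate $\Rb_p(BP_tA)$. Bars denote images in $G/H_{i-1}$, to which $\alpha$ descends. The symbol $\approx$ denotes equality up to $\negl$ in total variation.

For $r\in\RR$, the image $\phi_r$ of $A_i(r)$ is the heat measure at time $e^{2r}$ on the Euclidean space $V=H_i/H_{i-1}$. In particular the $\phi_r$ commute. For all $r,r'\in\RR$ and $s\ge1$,
\begin{equation}\label{eq:gauss}
\phi_r\delta_g=\delta_g\phi_{r-\alpha(g)},\qquad\|(1-\phi_r)\phi_{r'}\|\lesssim e^{r-r'},\qquad\|(1-\phi_r)\bar P_s\|\lesssim e^r.
\end{equation}
The identity follows from \ref{m:3}. The two bounds follow by integrating the estimates $\|(1-\delta_v)\phi_{r'}\|\lesssim e^{-r'}\|v\|$ and $\|(1-\delta_v)\bar P_1\|\lesssim\|v\|$, $v\in V$, against $\phi_r$. The last of these is a consequence of \ref{f:heat}.

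\smallskip
\emph{I. Case $\alpha=0$.}
Let $B_1=1-A_i(\lambda^{1/2}\rho)$ and fix an integer $k\ge1$. By \eqref{eq:curve} and Lemma \ref{lem:tails},
\[
\|B_1P_{t/k}\|_{2\to2}\lesssim\lambda^{1/2}\rho\,t^{-1/2}=\lambda^{-1/2}.
\]
By \eqref{eq:gauss}, $\bar B_1$ commutes with all measures on $G/H_{i-1}$, and $\bar B\bar B_1\approx\bar B$. So $\bar B\bar P_t\approx\bar B(\bar B_1\bar P_{t/k})^k$. Lemma \ref{lem:quotient}, applied to $BP_t-B(B_1P_{t/k})^k$, gives $\|BP_tA\|_{2\to2}\lesssim\lambda^{-k/2}$. As $k$ is arbitrary, $BP_tA$ is negligible by interpolation.

\smallskip
\emph{II. Case $\alpha\ne0$: an estimate on every $L^r$.}
Take $\epsilon$, $\tau=t/2$, $\kappa$ and $\theta$ as in Lemma \ref{lem:ladder}. Since $0\le\kappa\le P_\tau$, the family $\kappa$ has range $1$. By \eqref{eq:gauss}, $\|\bar B\delta_g\bar P_s\|\lesssim e^{\rho-\alpha(g)}$ for $s\ge1$. Integration against $\theta$ gives
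\begin{equation}\label{eq:BK}
\bar B\bar P_\tau\approx\bar B\bar\kappa.
\end{equation}
By Lemma \ref{lem:quotient}, $BP_tA-B\kappa P_\tau A$ is negligible. Hence
\begin{equation}\label{eq:Lr}
\Rb_r(BP_tA)\lesssim\lambda^{2\epsilon-1}\qquad\forall r\in(1,\infty).
\end{equation}

\smallskip
\emph{III. Case $\alpha\neq0$: a better estimate on $L^2$.}
Let $R=\lambda^\epsilon\rho$ and $\beta=\phi_{-R}(1-\phi_\rho)$. By \eqref{eq:gauss} and \eqref{eq:BK}, $\bar B\bar P_\tau\approx\beta\bar P_\tau\approx\beta\bar\kappa$. So, with $S=BP_t$,
\[
\overline{SS^*}=(\bar B\bar P_\tau)\bar P_t(\bar B\bar P_\tau)^*\approx\beta\omega\beta,\qquad\text{where }\omega=\bar\kappa\bar P_t\bar\kappa^*.
\]
Now
\[
\beta\delta_g\beta=\delta_g\,\big[(1-\phi_{\rho-\alpha(g)})\phi_{-R}\big]\,\big[(1-\phi_\rho)\phi_{-R-\alpha(g)}\big].
\]
By \eqref{eq:gauss}, the first bracket has total variation $O(e^{-R})$ if $\alpha(g)\ge3R$, and so does the second if $\alpha(g)\le-3R$. Moreover, the image of $P_t$ under $\alpha$ has density $O(t^{-1/2})$. Therefore
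\[
\|\overline{SS^*}\|\lesssim\omega\{|\alpha|\le3R\}+\negl\lesssim\|\kappa\|^2Rt^{-1/2}+\negl\lesssim\lambda^{5\epsilon-3}.
\]
Let $A'=A_{i-1}(\lambda^{a'}\rho)$ with $1<a'<a$. The family $(1-A')S$ has range $a'$ and zero image, so $(1-A')SA$ is negligible. Also $\|A'S\|_{2\to2}^2\le\|SS^*A'\|_{2\to2}\lesssim\lambda^{5\epsilon-3}$, by Lemma \ref{lem:quotient}. It follows that
\begin{equation}\label{eq:L2}
\Rb_2(BP_tA)\lesssim\lambda^{(5\epsilon-3)/2}.
\end{equation}

To conclude, interpolate between \eqref{eq:L2} and \eqref{eq:Lr}, with $1/p=\vartheta/2+(1-\vartheta)/r$. This gives $\Rb_p(BP_tA)\lesssim\lambda^{3\epsilon-1-\vartheta/2}$. As $r\to\infty$ (if $p\ge2$) or $r\to1$ (if $p<2$), the exponent $1+\vartheta/2$ tends to $\gamma_p$. Since $\epsilon$ is arbitrary, the proof is complete.
\end{proof}

\begin{prp}\label{prp:key}
The following hold on any model group.
\begin{enumerate}[label=(\roman*)]
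\item\label{k:L} The family $1-P^L_{\rho^2}$ is good.
\item\label{k:E} Let $\sigma$ be a finite measure with finite moments of all orders and zero image in $G/E$. Then $\|\sigma P_t\|_{p\to p}\lesssim(1+t)^{-\gamma/2}$ for all $\gamma<\gamma_p$.
\end{enumerate}
\end{prp}
\begin{proof}
The family $1-A_0(\rho)=0$ is good. By Proposition \ref{prp:layer}, Lemma \ref{lem:lift} and induction, $1-A_M(\rho)$ is good. Recall that $H_M=E$.

Let $t=\lambda^2\rho^2$ and $a>1$. By Lemma \ref{lem:quotient}, $(P_t-P_t^L)A_M(\lambda^a\rho)$ is negligible. Moreover
\[
\Rb_p\big((1-P^L_{\rho^2})P^L_t\big)=\Rb_p\Big(\int_t^{t+\rho^2}s\Delta_LP^L_s\frac{\di s}{s}\Big)\lesssim\lambda^{-2}.
\]
So $1-P^L_{\rho^2}$ is good modulo $E$, and \ref{k:L} follows from Lemma \ref{lem:lift}.

For \ref{k:E}, note that the constant family $\sigma$ has range $0$. Take $\rho=1$ and $A=A_M(\lambda^a)$ with $a\in(0,1)$. By Lemma \ref{lem:quotient} and the goodness of $1-A_M(\rho)$,
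\[
\|\sigma P_{\lambda^2}\|_{p\to p}\le\|\sigma A\|_{p\to p}+\|\sigma\|\,\|(1-A)P_{\lambda^2}\|_{p\to p}\lesssim\lambda^{-\gamma(1-a)}
\]
for all $\gamma<\gamma_p$. Since $a$ can be arbitrarily small, \ref{k:E} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
By Lemma \ref{lem:model} and transference, we may assume that $G=E\rtimes L$ is a model group and that $Z$ is in the Lie algebra of $E$. Now apply Proposition \ref{prp:key}\ref{k:E} to $\sigma=ZP_1$.
\end{proof}

\begin{rem}\label{rem:sharp}
In the setting \eqref{eq:MV}, the estimate of Theorem \ref{thm:decay} fails for $Z=X_1$ if $\gamma>1+1/p$. Suppose that it holds; we may assume $\gamma<2$. It then holds for all $t>0$, by \cite[Proposition 3.1]{MV}. Apply \ref{f:transf} to the representation $\pi(z,v)f(u)=e^{ie^uz_1}f(u+v)$ on $L^p(\RR)$, where $z_1$ is the coordinate of $z$ along $\breve X_1$. With $\mathcal H=-\partial_u^2+e^{2u}$, we get $\|e^ue^{-t\mathcal H}\|_{p\to p}\lesssim t^{-\gamma/2}$. From $f=e^{-n^2\mathcal H}f+\int_0^{n^2}e^{-t\mathcal H}\mathcal Hf\di t$ we deduce that
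\[
\|e^uf\|_p\lesssim n^{-\gamma}\|f\|_p+n^{2-\gamma}\|\mathcal Hf\|_p.
\]
The Macdonald function $K_0(e^u)$ is annihilated by $\mathcal H$ and has bounded derivative in $u$. Take $f(u)=K_0(e^u)\chi(u/n)$, with $\chi\in C_c^\infty(\RR)$ equal to $1$ near $0$. As $n\to\infty$ the left-hand side is bounded below, while the right-hand side is $O(n^{1+1/p-\gamma})$. This is a contradiction.
\end{rem}

\section{Riesz transforms}\label{s:riesz}

\subsection{Definition of the Riesz transforms}\label{ss:def}

Let $G$ be any connected Lie group and let $Y,Z$ be horizontal. Since $\sum_j\|X_jf\|_2^2=\|\Delta^{1/2}f\|_2^2$, the operators $Y(\epsilon+\Delta)^{-1/2}$ are uniformly bounded on $L^2(G)$. By the spectral theorem they converge strongly as $\epsilon\to0^+$, and $Y\Delta^{-1/2}$ denotes the limit. (If $G$ is compact, it vanishes on constants.) We set
\[
\Delta^{-1/2}Z=-(Z\Delta^{-1/2})^*,\qquad Y\Delta^{-1}Z=(Y\Delta^{-1/2})(\Delta^{-1/2}Z).
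\]
These definitions agree with those in \cite[Section 4.1]{MV}.

\subsection{Proof of Theorem \ref{thm:main}}

It is enough to show that the $X_j\Delta^{-1/2}$ are bounded on $L^p(G)$ for all $p\in(1,\infty)$. The other assertions then follow by duality, since
\[
X_jf=(X_j\Delta^{-1/2})\Delta^{1/2}f,\qquad\Delta^{1/2}f=\sum_j(X_j\Delta^{-1/2})^*X_jf.
\]
By Fatou's lemma, we need only bound $X_j(\epsilon+\Delta)^{-1/2}$ uniformly in $\epsilon>0$.

\smallskip
\emph{I. Reduction to model groups.}
The functions $(\omega+x)^{1/2}(1-e^{-x})(\epsilon+x)^{-1/2}$ are bounded in the right half-plane, uniformly in $\epsilon$. By \ref{f:local} and the $H^\infty$ calculus, the operators $X_j(1-P_1)(\epsilon+\Delta)^{-1/2}$ are uniformly bounded on $L^p(G)$. It remains to consider the finite measures
\begin{equation}\label{eq:infty}
X_jP_1(\epsilon+\Delta)^{-1/2}=X_jP_1\int_0^\infty e^{-\epsilon t}P_t\frac{\di t}{\sqrt{\pi t}}.
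\end{equation}
If $G$ is not amenable, then $\|P_t\|_{p\to p}\le e^{-ct}$ by \ref{f:gap} and interpolation, and the bound follows.

If $G$ is amenable, then by Lemma \ref{lem:model} and transference, applied to \eqref{eq:infty}, we may assume that $G=E\rtimes L$ is a model group. By \ref{f:poly} we may also assume that $E$ is nontrivial. As the $\Delta^{1/2}(\epsilon+\Delta)^{-1/2}$ are uniformly bounded, it suffices to prove that
\begin{equation}\label{eq:goal}
\|X_jP_1f\|_p\lesssim\|h\|_p,\qquad\text{where }h=\Delta^{1/2}f,
\end{equation}
for all $f$ in the $L^p$-domain of $\Delta^{1/2}$.

Since $G$ is not compact, $P_tf\to0$ in $L^p(G)$ as $t\to\infty$. So, with $\psi(x)=x^{1/2}e^{-x}$,
\begin{equation}\label{eq:repro}
f=2\int_0^\infty\Delta P_{2t}f\di t=2\int_0^\infty P_t\,\psi(t\Delta)h\,\frac{\di t}{\sqrt t}
\end{equation}
as an improper integral in $L^p(G)$. Fix $\gamma\in(1,\gamma_p)$.

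\smallskip
\emph{II. Replacing $X_j$ by $Y_j$.}
By \ref{f:heat} on $G$ and on $L$, the measure $\sigma=X_jP_1-Y_jP_1^L$ has finite moments of all orders. Its image in $G/E$ is zero. By \eqref{eq:repro} and Proposition \ref{prp:key}\ref{k:E},
\[
\|\sigma f\|_p\lesssim\|h\|_p\int_0^\infty(1+t)^{-\gamma/2}\frac{\di t}{\sqrt t}\lesssim\|h\|_p.
\]
In the coordinates $g=zl$, the measure $\mu$ is the product of Haar measures on $E$ and $L$, and the $Y_j$ act on the variable $l$ only. So we may apply Alexopoulos's theorem \ref{f:poly} on each coset $zL$. With $F=P_1^Lf$, we obtain
\begin{equation}\label{eq:toL}
\|X_jP_1f\|_p\le\|\sigma f\|_p+\|Y_jF\|_p\lesssim\|h\|_p+\|\Delta_L^{1/2}F\|_p.
\end{equation}

\smallskip
\emph{III. Comparing $\Delta_L$ with $\Delta$.}
Let $B_\rho=1-P^L_{\rho^2}$. The substitution $t=\lambda^2\rho^2$ in \eqref{eq:repro} gives
\[
\rho^{-1}B_\rho f=4\int_0^\infty B_\rho P_{\lambda^2\rho^2}\,\psi(\lambda^2\rho^2\Delta)h\di\lambda.
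\]
For all $\lambda>0$ we have $\Rb_p(\{B_\rho P_{\lambda^2\rho^2}:\rho\ge1\})\lesssim(1+\lambda)^{-\gamma}$. This is Proposition \ref{prp:key}\ref{k:L} if $\lambda\ge2$, and follows from the R-boundedness of the two semigroups otherwise. The bound is integrable in $\lambda$. So Minkowski's inequality and \eqref{eq:LP} for $\Delta$ give
\begin{equation}\label{eq:final}
\|B_1f\|_p+\Big\|\Big(\int_1^\infty|\rho^{-1}B_\rho f|^2\frac{\di\rho}{\rho}\Big)^{1/2}\Big\|_p\lesssim\|h\|_p.
\end{equation}
On the other hand, by \eqref{eq:LP} for $\Delta_L$ and the function $x^{-1/2}(1-e^{-x})$,
\[
\|\Delta_L^{1/2}F\|_p\lesssim\Big\|\Big(\int_0^\infty|\rho^{-1}B_\rho F|^2\frac{\di\rho}{\rho}\Big)^{1/2}\Big\|_p.
\]
Since $B_\rho F=P_1^LB_\rho f$, the part $\rho\ge1$ is controlled by \eqref{eq:final}. For $\rho\le1$ we write
\[
\rho^{-1}B_\rho F=\rho\,\Big(\rho^{-2}\int_0^{\rho^2}P_s^L\di s\Big)\Delta_LF.
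\]
By R-boundedness, this part contributes at most $C\|\Delta_LF\|_p$. Finally, $xe^{-x}/(1-e^{-x})$ is bounded and holomorphic in every sector of half-angle less than $\pi/2$. Hence $\|\Delta_LF\|_p\lesssim\|B_1f\|_p\lesssim\|h\|_p$, by \eqref{eq:final}.

Thus $\|\Delta_L^{1/2}F\|_p\lesssim\|h\|_p$, and \eqref{eq:toL} yields \eqref{eq:goal}. \qed

\subsection{Proof of Theorem \ref{thm:weak}}

We work in the setting \eqref{eq:MV}, with the notation of \cite{MV}. Thus $e^{sD}$ are the dilations of $N$, $Q$ is its homogeneous dimension, $h_t$ and $h_t^N$ are the heat kernels on $G$ and $N$, and $k^*$ is the convolution kernel adjoint to $k$. The idea of expanding the part at infinity into oscillating bumps comes from the Haar-like expansions of \cite{GS}, also used in \cite{Ma}. Our version needs only size estimates for the coefficients.

We may assume that $Y=X_j$ with $j\ge1$. By \cite[Proposition 4.1]{MV},
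\[
\sqrt\pi\,(X_j\Delta^{-1/2})^*=\int_0^1(X_jP_t)^*\frac{\di t}{\sqrt t}+\int_1^\infty(X_jP_t)^*\frac{\di t}{\sqrt t}.
\]
The first term is of weak type $(1,1)$. Indeed, as observed in \cite{MP}, the small-time bounds of \cite[Proposition 3.1]{MV} show that its dyadic pieces satisfy the hypotheses of \cite[Theorem 2.3 and Remark 2.4]{MV}. Let $T$ be the second term.

\smallskip
\emph{I. The kernel of $T$.}
By \cite[proof of Proposition 3.7]{MV},
\[
(X_jh_t)^*(z,w)=\int_0^\infty\Psi_t(\xi)\,e^{-(\cosh w)/\xi}\,(\breve X_jh^N_{e^w\xi/2})^*(z)\di\xi,
\]
where
\[
\Psi_t(\xi)=\frac{e^{\pi^2/(4t)}}{\xi^2\sqrt{4\pi^3t}}\int_0^\infty\sinh\theta\,\sin\frac{\pi\theta}{2t}\,\exp\Big(-\frac{\theta^2}{4t}-\frac{\cosh\theta}{\xi}\Big)\di\theta.
\]
We use the bounds $|\sin x|\le|x|$ and $\int_1^\infty\theta t^{-2}e^{-\theta^2/(4t)}\di t\lesssim(1+\theta)^{-1}$, and then substitute $\cosh\theta=\xi y$. This gives
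\[
\xi\int_1^\infty|\Psi_t(\xi)|\frac{\di t}{\sqrt t}\lesssim\int_0^\infty\frac{e^{-y}\di y}{1+|\log(\xi y)|}\lesssim\frac1{1+|\log\xi|}.
\]
The function $\varphi=(\breve X_jh_1^N)^*$ is a Schwartz function on $N$ with integral zero. If $\varphi_s(z)=e^{-Qs}\varphi(e^{-sD}z)$, then $(\breve X_jh^N_{e^{2s}})^*=e^{-s}\varphi_s$. After the substitution $\xi=2e^{2s-w}$, the convolution kernel of $T$ becomes $\int_\RR\Gamma(s,w)\varphi_s(z)\di s$, where
\[
|\Gamma(s,w)|\lesssim\frac{e^{-s}\exp(-e^{-2s}/4)}{1+|2s-w|}\lesssim\frac{e^{-|s|/2}}{1+|w|}.
\]
So, for $f\in C_c(G)$, we have $Tf=\sum_{m\in\ZZ}T_mf$ with
\[
T_mf(z,u)=\int_m^{m+1}\int_\RR\int_N\Gamma(s,u-v)\,\varphi_{s+v}(y^{-1}z)\,f(y,v)\di y\di v\di s.
\]

\smallskip
\emph{II. Expansion into bumps.}
For $n\in\ZZ$, take a maximal $e^n$-separated subset of $N$ for the Carnot--Carath\'eodory distance. Let $\mathcal D_n$ be an associated partition of $N$ into Voronoi cells $I$, with centres $z_I$ and measures $|I|\sim e^{Qn}$. Fix $m$. For $k\in\ZZ$ and $I\in\mathcal D_{k+m}$, set
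\[
b_I(u)=\frac{e^{-|m|/2}}{1+|u-k|}\,\frac1{|I|}\int_{I\times[k,k+1)}|f|\di\mu.
\]
Splitting $f$ along the sets $I\times[k,k+1)$, we obtain
\[
T_mf(\cdot,u)=\sum_Ib_I(u)\,\varphi_{I,u}.
\]
Here the $\varphi_{I,u}$ have integral zero, and the functions $z\mapsto\varphi_{I,u}(z_I\cdot e^{nD}z)$, for $I\in\mathcal D_n$, lie in a fixed bounded subset of the Schwartz class.

If $I\in\mathcal D_n$, $I'\in\mathcal D_{n'}$ and $n\le n'$, then the cancellation of $\varphi_{I,u}$ and the mean value theorem give
\[
|\langle\varphi_{I,u},\varphi_{I',u}\rangle|\lesssim e^{n-n'}|I|\,\big(1+e^{-n'}|z_I^{-1}z_{I'}|_N\big)^{-Q-1}.
\]
Hence $\sum_{I'}|\langle\varphi_{I,u},\varphi_{I',u}\rangle|\lesssim|I|$, the sum running over all scales. For any coefficients $c_I\ge0$ we therefore have
\[
\int_N\Big|\sum_Ic_I\varphi_{I,u}\Big|^2\lesssim\sum_Ic_I^2|I|,\qquad\int_N\Big|\sum_Ic_I\varphi_{I,u}\Big|^{1/2}\lesssim\sum_Ic_I^{1/2}|I|.
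\]
The first bound is Schur's test, and the second follows from the subadditivity of the square root.

\smallskip
\emph{III. The weak type estimate.}
Let $\eta>0$. Apply the first bound to the terms with $b_I(u)\le\eta$ and the second to the others. By Chebyshev's inequality,
\[
|\{z\in N:|T_mf(z,u)|>\eta\}|\lesssim\sum_I|I|\,\Theta(b_I(u)/\eta),\qquad\Theta(x)=\min\{x^2,x^{1/2}\}.
\]
Now $\int_\RR\Theta(x/(1+|u|))\di u\le6x$ for all $x\ge0$. Integration in $u$ thus gives
\[
\mu\{|T_mf|>\eta\}\lesssim e^{-|m|/2}\,\|f\|_1/\eta.
\]
We use this with $\eta$ replaced by $c\,e^{-|m|/4}\eta$, where $c\sum_me^{-|m|/4}=1$, and sum over $m$. The result is $\mu\{|Tf|>\eta\}\lesssim\|f\|_1/\eta$. \qed

\end{document}
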